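\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sC}{\bar{\mathcal C}}\newcommand{\sD}{\mathcal D}\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}\newcommand{\sI}{\mathcal I}\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}\newcommand{\sO}{\mathcal O}\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}\newcommand{\sU}{\mathcal U}\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}\newcommand{\sX}{\mathcal X}\newcommand{\sZ}{\mathcal Z}
\newcommand{\be}{\mathbf e}\newcommand{\bp}{\mathbf p}\newcommand{\bK}{\mathbf K}
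\newcommand{\bu}{\mathbf u}\newcommand{\bx}{\mathbf x}\newcommand{\bc}{\mathbf c}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\epsilon}\newcommand{\rd}{\partial}\newcommand{\La}{\Lambda}
\newcommand{\spinc}{\ensuremath{\mathrm{spin}^c}}
\newcommand{\Bl}{\operatorname{Bl}}\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\Ind}{\operatorname{Ind}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname*{Res}}

\begin{document}
\title[Witten's conjecture for families]{PU(2) Monopoles and Witten's Conjecture for Families of Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the Donaldson invariants of a smooth family of closed four-manifolds, over a closed oriented base $B$ of any dimension and topology, in terms of the Seiberg--Witten invariants of the family. The result is Witten's formula, corrected by an infinite sequence of universal polynomials in the vertical characteristic classes. We assume that $b^+>\dim B+1$ and that the total space carries a vertical \spinc\ structure and a class with positive square on the fibers. We make no assumption about gluing maps, simple type, or the first Betti number.
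\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Feehan and Leness \cite[Theorem 1.1]{FL2a} used the PU(2)-monopole cobordism to prove Witten's formula \cite{W},
\begin{equation}\label{eq:Witten}
\mathbf D^w_X(h)=2^{2-c(X)}e^{Q_X(h,h)/2}\sum_{\mathfrak s}(-1)^{\frac12(w^2+w\cdot c_1(\mathfrak s))}SW_X(\mathfrak s)e^{\langle c_1(\mathfrak s),h\rangle},
\end{equation}
modulo $h^{c(X)}$, where $c(X)=-\frac14(7\chi+11\sigma)$. Their theorem concerns special classes $w$ on a four-manifold which has $b_1=0$ and odd $b^+\geq3$ and is abundant, effective, and of Seiberg--Witten simple type. In this article we prove a formula, valid in all degrees, for smooth \emph{families} of four-manifolds. It reduces to \eqref{eq:Witten} when the base is a point and the fiber has simple type.

Let $\pi:\sX\to B$ be a smooth bundle over a closed, connected, oriented manifold, whose fiber $X$ is a closed, connected, oriented four-manifold. We assume that the monodromy preserves the orientation and a homology orientation of $X$. We write $\chi,\sigma,b^+$ for the invariants of $X$, and $\be,\bp$ for the Euler and Pontrjagin classes of the vertical tangent bundle. Integration along the fiber is denoted by $\pi_*$, and expressions such as $w^2$ or $w\cdot K$ are intersection numbers on a fiber. Cohomology has rational coefficients unless we say otherwise.

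\begin{defn}
The family is \emph{polarized} if its vertical tangent bundle has a \spinc\ structure and there is a class $H\in H^2(\sX;\ZZ)$ with $H^2>0$. A class $w\in H^2(\sX;\ZZ)$ is \emph{admissible} if it is odd on some element of $H_2(X;\ZZ)$.
\end{defn}

Smooth families of polarized projective surfaces are examples; see also Corollary \ref{cor:finite}.

Let $w$ be admissible and $\kappa\in\ZZ-\frac14w^2$. Let $\bar M^w_\kappa\to B$ be the Uhlenbeck-compactified moduli space of anti-self-dual connections of charge $\kappa$ on the fibers. Its expected dimension is
\[
d_\kappa=8\kappa-\tfrac32(\chi+\sigma)+\dim B .
\]
A class $\alpha\in H^i(\sX)$ defines $\mu(\alpha)=-\frac14\pi_*(p_1(\fg)\,\alpha)\in H^i(\bar M^w_\kappa)$; see \S\ref{subsec:mu}. Let $z=\alpha_1\cdots\alpha_k$ be a formal product of homogeneous classes on $\sX$. Put $\alpha=\sum\theta_i\alpha_i$, where $\theta_i$ is a variable of the same parity as $\alpha_i$, and write $[z]$ for the coefficient of $\theta_1\cdots\theta_k$. For $\beta\in H^*(B)$ with $\deg\beta+\deg z=d_\kappa$, the Donaldson invariant of the family is
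\[
D^w_\kappa(\beta,z)=[z]\int_{\bar M^w_\kappa}\beta\,e^{\mu(\alpha)} .
\]
Let $M\to B$ be the Seiberg--Witten moduli space of the family, taken over all \spinc\ structures on the fibers. It is a finite union of closed oriented manifolds. Let $\bK\in H^2(M\times_B\sX)$ be the first Chern class of the universal \spinc\ structure, and $K$ its restriction to a fiber. When $b^+>\dim B+1$, the numbers $D^w_\kappa(\beta,z)$ and the integrals over $M$ below are independent of metrics and perturbations.

\begin{thm}\label{thm:main}
There are universal homogeneous polynomials $\sW_d\in\QQ[\bK,\be,\bp]$ of cohomological degree $2d$, for $d\geq3$, with the following property. Put
\[
\sW(\alpha)=4e^{\alpha/2}+4\bK e^{\alpha/4}+\tfrac1{32}(\bK^2+4\be+\bp)\alpha+\sum_{d\geq3}\sW_d\,e^{(2-d)\alpha/4}.
\]
For every polarized family with $b^+>\dim B+1$, every admissible $w$, and all $\kappa,\beta,z$ with $\deg\beta+\deg z=d_\kappa$,
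\begin{equation}\label{eq:main}
D^w_\kappa(\beta,z)=[z]\int_M(-1)^{\frac12(w^2+w\cdot K)}\,2^{\,2+\frac18(5K^2+4\chi+7\sigma)}\,\beta\,\exp\pi_*\sW(\alpha).
\end{equation}
\end{thm}

The polynomials $\sW_d$ are computed by the recursion in \S\ref{subsec:higher}. The first is
\[
\sW_3=\tfrac1{256}\,\bK(\bK^2+8\be+3\bp).
\]
They do not affect the contribution of a zero-dimensional component of $M$. In \S\ref{subsec:point} we recover \eqref{eq:Witten} and \cite[Theorem 1.1]{FL2a}.

\begin{cor}\label{cor:finite}
Suppose that $b_1(X)=0$, that $b^+>\dim B+1$, and that the monodromy acts on $H^2(X;\QQ)$ through a finite group, as it does when $B$ is simply connected. After pullback by a map $B'\to B$ of non-zero degree, the family is polarized and every class in $H^2(X;\ZZ)$ extends over the total space. Thus \eqref{eq:main} holds over $B'$ for every admissible class.
\end{cor}

We deduce Theorem \ref{thm:main} from a cobordism formula which also allows $b^+=\dim B+1$. Its coefficients come from the free energy $\sF(y,m,q)$ of Nekrasov's partition function with one flavor, defined in \S\ref{subsec:Nekrasov}.

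\begin{thm}\label{thm:cobordism}
Let $b^+>\dim B$, let $w$ be admissible, let $W$ be a vertical \spinc\ structure, and put $\La=c_1(W^+)+w$. Suppose that $n_a=\frac14(\La^2-\sigma)-\kappa$ is positive and that $\deg\beta+\deg z=d_\kappa$. For a generic family of metrics, and with $M$ defined by the perturbation in \S\ref{sec:cobordism},
\[
D^w_\kappa(\beta,z)=-2\Big(\frac m2\Big)^{n_a}[q^\kappa][z]\int_M(-1)^{\frac14(K-\La+w)^2}\beta\,\exp\pi_*\sF\big(\tfrac12\bK,m+\La,qe^\alpha\big).
\]
\end{thm}

The monopole cobordism was proposed by Pidstrigatch and Tyurin \cite{PT}. For a single manifold with $b_1=0$, Feehan and Leness later obtained a cobordism formula in all degrees, with undetermined coefficients and under a hypothesis on gluing maps \cite{FL5}. They deduced \eqref{eq:Witten} from it in \cite{FL7,FL8}. G\"ottsche, Nakajima, and Yoshioka \cite{GNY} proved \eqref{eq:Witten} for projective surfaces, starting from Mochizuki's formula \cite{Mo}. They also conjectured a formula of the kind in Theorem \ref{thm:cobordism} for a single smooth manifold of simple type. Physical derivations for one manifold without simple type, or with $b_1>0$, are in \cite{MW,MM}.

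Invariants of families were suggested by Donaldson \cite{D2} and have been developed in \cite{Ru,LL,Ko}, among other places. A field theory for the family Donaldson invariants is constructed in \cite{CMRS}. The main content of this article is the case $\dim B>0$, where we have not found \eqref{eq:main} in the literature.

Our result falls short of the statement one would most like, which is \eqref{eq:main} for every family with $b^+>\dim B+1$. We use the class $H$ to make the Dirac index positive, and we do not know how to do without it. Nor do we treat $SO(3)$ bundles whose $w_2$ has no integral lift.

\subsection{An outline of the proof of Theorem \ref{thm:main}}
The first step is to compute the contribution of a reducible monopole with $\ell$ bubbles. We never parameterize a neighborhood of such a point. Instead we regard its contribution as an equivariant class on $\Sym^\ell X$. We show that this class is local, in the sense that it is defined for any family of germs of four-manifolds with $\ell$ marked points. A local class is determined by its equivariant values on $\RR^4$, and the ADHM construction identifies those with Nekrasov's integrals.

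The second step is algebraic. We show that the Taylor coefficients of $\sF$, to all orders in $\be$ and $\bp$, are rational functions on a rational curve. Theorem \ref{thm:cobordism} then expresses the Donaldson invariant as a residue. Two other poles can contribute. One gives \eqref{eq:main}. The residue at the other vanishes, because it would otherwise grow exponentially with $\La^2$. This use of the residue theorem is taken from \cite{GNY}, and the second pole is the superconformal point of \cite{MMP}.

\subsection{A guide to the article}
Section \ref{sec:prelim} defines the virtual classes and the invariants. Section \ref{sec:reducibles} computes the contribution of a stratum of reducibles, and \S\ref{sec:cobordism} proves Theorem \ref{thm:cobordism}. Section \ref{sec:F}, which does not depend on the gauge theory, studies $\sF$. The proof of Theorem \ref{thm:main} is completed in \S\ref{sec:proof}.

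\section{Preliminaries}\label{sec:prelim}
In this section and the next, the base is any oriented manifold $P$. The fibers may be disconnected, in which case charges are prescribed on each component. We fix vertical metrics, a vertical \spinc\ structure $W$, a line bundle $w$, connections on both, and a number $p>4$. We use \v Cech cohomology.

\subsection{Ideal configurations}
A \emph{configuration} $c=(b,E,A,\Phi)$ consists of
\begin{itemize}
\item a point $b\in P$ and a $U(2)$ bundle $E\to X_b$ with an isomorphism $\det E\cong w$;
\item an $L^p_1$ connection $A$ on $E$ inducing the given connection on $w$;
\item an $L^p_1$ section $\Phi$ of $W^+\otimes E$.
\end{itemize}
We take configurations up to isomorphism, so the gauge group consists of automorphisms of determinant one. We write $\fg$ for the adjoint bundle, $F_A$ for the trace-free curvature, and $\kappa(E)=-\frac14p_1(\fg)$ for the charge.

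Suppose also given a bundle $E_0\to\sX$ with determinant $w$ and a connection $A_0$. Let $\HH(E_0,E)$ be the real rank-four bundle of real multiples of unitary isomorphisms $E_0\to E$ compatible with the determinants. A \emph{marked} configuration includes an $L^p_2$ section $s$ of this bundle. Put
\[
\sE(c)=(F_A^+,\ D_A\Phi,\ \nabla^*\nabla s),\qquad s\cdot(\eta,\psi,\nu)=(s\eta s^*,\ s\psi,\ s\nu),
\]
where $(\eta,\psi,\nu)$ is a triple of the same kind on $E_0$. We omit $s$, or both $s$ and $\Phi$, when they are not needed.

An \emph{ideal configuration} of charge $\kappa$ and level $\ell$ is a pair $(c,\bx)$, where $c$ has charge $\kappa-\ell$ and $\bx\in\Sym^\ell X_b$. Let $\sC^R$ consist of those for which $\sE(c)$, $\Phi$, and $s$ are bounded by $R$ in $L^\infty$. A sequence in $\sC^R$ converges to $(c,\bx)$ if the base points converge and the following hold.
\begin{itemize}
\item After isomorphisms over the complement of $\bx$, the pairs $(A,\Phi)$ converge weakly in $L^p_{1,\mathrm{loc}}$ and the sections $s$ converge weakly in $L^p_{2,\mathrm{loc}}$.
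\item The Chern--Weil measures, including the point masses, converge as distributions.
\end{itemize}
We give $\sC=\bigcup_R\sC^R$ the direct limit topology.

\begin{lem}\label{lem:compact}
\begin{enumerate}
\item The space $\sC^R$ is metrizable and proper over $P$.
\item The functions $\|\Phi\|_\infty$ and $\|s\|_\infty$ are continuous on $\sC^R$.
\item The points with reducible connection form a closed subset, on which the level is locally constant.
\item Let $\Omega$ be a compact domain in the fiber, possibly the whole fiber. Let $\Delta_A$ be the Dirichlet Laplacian $\nabla^*\nabla$ on $E$ or on $\HH(E_0,E)$ over $\Omega$. Along a convergent sequence its resolvents converge in $L^2$ operator norm. Normalized eigensections with bounded eigenvalue are uniformly bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is Uhlenbeck's theorem for connections with bounded $F^+$; see \cite[\S4.4]{DK} and \cite[\S3]{Kr}. The energy is bounded by the Chern--Weil formula, so gauge fixing and elliptic estimates give convergence off a finite set. The limit extends over that set in $L^2_1$ by \cite{U}, and then in $L^p_1$ by regularity in Coulomb gauge. The multiplicities are positive integers because $F^+$ does not concentrate. The bounded limits $\Phi$ and $s$ satisfy their equations weakly across the points, and so are regular there.

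The Weitzenb\"ock formula gives $\Delta|\Phi|^2\leq C+\operatorname{div}V$, with $|V|\leq|\Phi||D_A\Phi|$ up to a constant. Likewise $\Delta|s|^2\leq C$. By the maximum principle \cite[Theorem 8.16]{GT}, the supremum of either function on a ball of radius $r$ exceeds its supremum on the boundary by at most $Cr$. This proves (2).

The curvature of a reducible connection is a closed two-form, bounded in $L^2$ and with bounded self-dual part. It is therefore bounded in $L^p$ and cannot concentrate. This proves (3).

Sections supported away from $\bx$ are dense in $L^2_1$. By Kato's inequality, a sequence of sections with bounded covariant $L^2_1$ norms is bounded in $L^4$, and hence has a subsequence converging in $L^2$. These two facts give norm convergence of the resolvents. Kato's inequality also bounds the eigensections.
\end{proof}

\subsection{Virtual classes}\label{subsec:virtual}
A \emph{tame term} on an open subset of $\sC$ assigns to $(c,\bx)$ a section $\sT(c)$ of the target of $\sE$, naturally under isomorphisms and independently of $\bx$. We require it to be locally bounded in $L^\infty$ and continuous in $L^1$. On each level it must extend to a smooth map into $L^p$ with compact derivative. Tame sections of a finite-rank bundle over $P$ are defined in the same way. A \emph{system} is a pair of equations
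\[
\sE(c)+\sT(c)=0,\qquad \fh(c)=0,
\]
where $\sT$ is tame and $\fh$ is a tame section of an oriented bundle $\Upsilon$.

\begin{lem}\label{lem:perturb}
Suppose that, on each component of $\Omega$, either $\Phi$ or $s$ is not identically zero. Then there are tame terms, depending only on the restriction of a configuration to $\Omega$, whose values at $c$ span a dense subspace of $L^p(\Omega)$. If instead $\Omega$ is connected and $A$ is irreducible, the same holds for the first component of the target, with terms depending only on $A$.
\end{lem}

\begin{proof}
Consider the finite-rank operators
\[
\mathsf k=\varphi_0(\Delta_A)f_1\varphi_1(\Delta_A)\cdots f_j\varphi_j(\Delta_A)
\]
on sections of $E$, where $\varphi_i\in C^\infty_c(\RR)$ and the $f_i$ are smooth functions. Let $\varsigma$ be either a contraction of $\Phi$ with a fixed spinor or the image under $s$ of a fixed section of $E_0$. By Lemma \ref{lem:compact}(4), the section $\mathsf k\varsigma$ and the diagonal value $\mathsf k(x,x)$ of the kernel have the boundedness and continuity required of a tame term. They depend smoothly on $c$ with values in $L^p_2$.

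An operator commuting with all the $\mathsf k$ commutes with functions and with $\Delta_A$, so it is a parallel endomorphism. By the double commutant theorem, the closed span of the $\mathsf k\varsigma$ is the space of $L^2$ sections of a parallel subbundle. Eigensections span every interior fiber of that subbundle. Hence, for a given interior point $x$, some $\mathsf k\varsigma$ is non-zero at $x$. With a local section of $w$ it determines a section $\tilde s$ of $\HH(E_0,E)$, for a local choice of $E_0$, which is invertible near $x$. The terms $\tilde s\cdot(\eta,\psi,\nu)$ prove the first assertion.

If $A$ is irreducible, the $\mathsf k$ span a weakly dense set of operators. The values $\mathsf k(x,x)$ then span $\operatorname{End}E_x$, which proves the second assertion.
\end{proof}

We use Donaldson's orientations \cite{D1}. At a reducible connection on $L_1\oplus L_2$, the anti-self-dual deformation operator splits into two parts. One is $d^*+d^+$ on imaginary forms, which we orient by the homology orientation, using the first diagonal entry. The other is a complex operator twisted by $L_1^{-1}L_2$. Adding an instanton, with the complex orientation of its framed moduli space, identifies the determinant lines for different charges. The standard orientation is $(-1)^{c_1(L_1)^2}$ times the one so obtained. Dirac operators have the complex orientation.

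Let $Z$ be the set of ideal solutions of a system, and let $d$ be the expected dimension of its top level. Assume that every solution satisfies the first hypothesis of Lemma \ref{lem:perturb}. For unmarked systems on connected fibers we also allow solutions with $A$ irreducible and $\Phi=0$, provided that either spinors are omitted or the Dirac index $n_a$ is positive. Level $\ell$ has expected dimension at most $d-2\ell$. If spinors are present, its part with $\Phi=0$, which we treat as a separate stratum in the unmarked case, has expected dimension $d-2n_a-4\ell$.

By Lemma \ref{lem:compact}(2), all approximate solutions near a given solution lie in one $\sC^R$. In particular $Z$ is locally compact. By ellipticity, each level of $Z$ has its usual topology.

Take countably many of the terms in Lemma \ref{lem:perturb}, multiplied by cutoff functions on the total space, together with sections of $\Upsilon$. With rapidly increasing weights they generate a Banach space of tame perturbations, as in \cite[\S3]{Kr}. By the Sard--Smale theorem, a generic small perturbation makes every stratum regular. The perturbed solution set is then the union of an oriented $d$-manifold and a closed set of dimension at most $d-2$. It therefore has a Borel--Moore fundamental class.

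Given $\gamma\in H^d_c(Z)$, choose a relatively compact open set $\sO\subset\sC^R$ such that $\gamma$ comes from $Z\cap\sO$. Let $Z_\varepsilon$ be the set of points of $\bar\sO$ that solve the equations to within $\varepsilon$ in $L^\infty$. These compact sets decrease to $Z\cap\bar\sO$. By continuity of \v Cech cohomology, $\gamma$ extends to $H^d_c(Z_\varepsilon\cap\sO)$ for small $\varepsilon$, uniquely after $\varepsilon$ is decreased. We define $\int_Z\gamma$ by evaluating this extension on a perturbed solution set. A generic path of perturbations shows that the value is independent of choices. The resulting \emph{virtual class} $[Z]$ has the following properties.
\begin{enumerate}
\item[(V1)] It is compatible with restriction to open sets. It can be computed with any small tame perturbation for which all strata are regular.
\item[(V2)] If $Z'\subset Z$ is cut out by a further tame section of an oriented bundle, then $[Z']$ is the cap product of $[Z]$ with the pullback of the Thom class. Hence virtual classes commute with base change and are invariant under homotopies of systems.
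\item[(V3)] The virtual class of a product of marked systems is the product of their virtual classes.
\end{enumerate}
Indeed, (V1) follows from the same path argument. For (V2), choose a perturbation that is regular for both systems. For (V3), use a product perturbation.

The circle acts on configurations by rotating the isomorphism $\det E\cong w$. On unmarked configurations, $e^{i\theta}$ therefore acts by multiplying $\Phi$ by $e^{i\theta/2}$. In the marked case we shall have $E_0=L_1\oplus L_2$, and $e^{i\theta}$ also replaces $s$ by $s\circ\operatorname{diag}(1,e^{-i\theta})$. Write $H^*(BS^1)=\QQ[m]$.

For an equivariant system, the Borel construction over $\mathbb{CP}^N$ is again a system. By (V2) we obtain a $\QQ[m]$-linear integral $H^*_{c,S^1}(Z)\to\QQ[m]$ of degree $-d$. Restriction to the fixed set $F$ is an isomorphism after $m$ is inverted. The integral is thus given by a functional
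\[
H^*_c(F)\to\QQ[m^{\pm1}],
\]
which we call the \emph{localized class}. It depends only on a neighborhood of $F$, and it inherits (V1)--(V3).

\subsection{The Donaldson invariants of a family}\label{subsec:mu}
\begin{lem}\label{lem:mu}
Let $T\subset\sC^R$ be a compact set whose points have stabilizers in $\{\pm1\}$, and let $\sX_T$ be the pullback of $\sX$. There is a class $\bc\in H^4(\sX_T)$, natural in $T$, which equals $-\frac14p_1(\fg)$ on any compact set containing no bubble point. Over a family in one level whose bubble points are sections $x_i$, it equals $-\frac14p_1(\fg)+\sum_i\operatorname{PD}[x_i]$.
\end{lem}

\begin{proof}
Give $X_t$ the measure $|F_A|^2/8\pi^2+\sum\delta_{x_i}$. Let $N_t$ be the smallest open set with geodesically convex components that contains every point whose open $\varepsilon$-ball has measure greater than $\frac12$. The total measure is bounded, so $N_t$ lies in a disjoint union of boundedly many balls of radius $O(\varepsilon)$. The measure of an open ball is lower semicontinuous, and $N_t$ is built by repeatedly adjoining geodesic segments. Hence $N=\bigcup N_t$ is open in $\sX_T$.

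The universal $SO(3)$ bundle is defined on $\sX_T\setminus N$. Classify it by a map to a large oriented Grassmannian $\mathrm{Gr}$, and use this map to attach $\sX_T$ to $T\times\mathrm{Gr}$. We obtain a compact space $Y\to T$. The set $Y_t\setminus\mathrm{Gr}=N_t$ has contractible components, so $H^i(Y_t)=0$ for $i=1,2,3$. By the Leray spectral sequence, a locally constant choice of classes in $H^4(Y_t)$ determines a unique class on $Y$ that vanishes on $T\times\mathrm{pt}$.

The adjoint bundle of the configuration $t$ and the tautological bundle together form a bundle on $Y_t$. Choose $-\frac14p_1$ of this bundle, plus the classes of the bubble points in $H^4_c(N_t)$. To see that the choice is locally constant, take small balls about the bubble points of $t$. For nearby $t'$, the relative charge in each ball, counting bubbles, is the same as for $t$, by convergence of the Chern--Weil measures.

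Let $\bc$ be the pullback of the resulting class to $\sX_T$. Uniqueness shows that it is independent of the choices and has the stated properties.
\end{proof}

We put $\mu(\alpha)=\pi_*(\bc\,\alpha)$. Let $w$ be admissible and $b^+>\dim B$. No class congruent to $w$ modulo two is torsion, so a generic family of metrics has no reducible anti-self-dual connections. Thus the system $F_A^+=0$ has a virtual class, which defines $D^w_\kappa$. If $b^+>\dim B+1$, the same holds along a generic path of families of metrics.

Suppose that $B$ is a point and that the geometric representatives of \cite[\S2]{KM} are defined. By Lemma \ref{lem:mu}, our class $\mu(\alpha)$ is supported on the union of the corresponding representative and the locus where a bubble lies in the neighborhood used to define it. By the counting argument of \cite{KM}, these supports meet in a finite subset of the top level. So we recover the usual invariants.

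\subsection{The partition function}\label{subsec:Nekrasov}
Let $M(2,\ell)$ be the moduli space of framed torsion-free sheaves of rank two and charge $\ell$ on $\CC^2$. Give $\CC^2$ the weights $\eps_1,\eps_2$, and give the framing the weights $y$ and $m-y$. Let $\sV$ be the rank-$\ell$ bundle $H^1(E(-\ell_\infty))\otimes K_{\CC^2}^{1/2}$. Over the instantons it is the cokernel of the Dirac operator. Following Nekrasov \cite{Ne}, put
\[
\sZ_\ell=\int_{M(2,\ell)}\Eu(\sV),\qquad \sum_{\ell\geq0}q^\ell\sZ_\ell=\exp\Big(\frac1{\eps_1\eps_2}\sum_{k\geq1}q^kF_k(y,m)\Big),
\]
where the integral is defined by localization. The $F_k$ are regular at $\eps=0$, and symmetric and even in $(\eps_1,\eps_2)$; see \cite[\S3]{GNY}. We regard them as power series in $y$, $\be=\eps_1\eps_2$, and $\bp=\eps_1^2+\eps_2^2$. With $\lambda=m-2y$, one has $F_1=-m/(\lambda^2-(\eps_1+\eps_2)^2)$.

Let $\varphi(x)=\frac12x^2\log x-\frac34x^2$ and $\hat A(\rd)=\prod_i\frac{\eps_i\rd/2}{\sinh(\eps_i\rd/2)}$, where $\rd=d/dx$. The free energy is
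\begin{multline}\label{eq:F}
\sF(y,m,q)=-\tfrac14\lambda^2\log q+\big(2\cosh(\tfrac{\eps_1+\eps_2}2\rd)\hat A(\rd)\varphi\big)(\lambda)\\
-\big(\hat A(\rd)\varphi\big)(m-y)+\sum_{k\geq1}q^kF_k(y,m).
\end{multline}

\section{The contribution of a stratum of reducibles}\label{sec:reducibles}
\subsection{Split systems}
Let $E_0=L_1\oplus L_2$, let $A_0$ be a direct sum connection, and let $\Phi_0$ be a smooth section of $W^+\otimes L_1$. We call $c_0=(E_0,A_0,\Phi_0,1)$ the \emph{background}. We allow an extra unknown $\xi$ in an equivariant vector bundle $\Xi\to P$. The metric and connections may depend invariantly on $\xi$. The weights of $\Xi$ and $\Upsilon$ are zero or one.

\begin{defn}
A \emph{split system} is an equivariant marked system with parameter $(b,\xi)$ such that, for every $b\in P$, the background with $\xi=0$ is a solution, and the linearization $\sL_b$ there, with $b$ held fixed, is invertible on $S^1$-fixed vectors.
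\end{defn}

The index of $\sL$ is then a complex virtual bundle of weight one. We orient the system by the orientation of $P$, this complex structure, and addition of instantons.

Consider ideal solutions of charge $\kappa(E_0)+\ell$ near $c_0\times\Sym^\ell_P\sX$. A fixed point has a reducible connection. By Lemma \ref{lem:compact}(3) it lies in level $\ell$, and by the inverse function theorem it lies in $c_0\times\Sym^\ell_P\sX$. This fixed set is an oriented rational homology manifold. The localized class is therefore dual to a class
\[
\zeta\in H^*(\Sym^\ell_P\sX)[m^{\pm1}].
\]
Put $y=\frac12c_1(W^+)+c_1(L_1)$ and $\La=c_1(W^+)+c_1(E_0)$.

\begin{thm}\label{thm:local}
Let $P$ be closed. The pullback of $\zeta$ to the fiber power $\sX^\ell_P$ is
\begin{equation}\label{eq:local}
\frac1{\Eu(\Ind\sL)}\sum_{\mathcal P}\prod_{J\in\mathcal P}|J|!\;\Delta_{J*}F_{|J|}(y,m+\La).
\end{equation}
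Here $\mathcal P$ runs over the partitions of $\{1,\dots,\ell\}$, and $\Delta_J$ is the diagonal in the factors indexed by $J$.
\end{thm}

The proof occupies the rest of this section. Pull the system back to the base $\sX^\ell_P$. We may then assume that we have sections $\bx=(x_1,\dots,x_\ell)$ of the family, and our task is to compute $\bx^*\zeta$. This class depends only on the system near $(c_0,\bx)$.

\subsection{Reduction to a standard form}
Where $s\neq0$, write $s=e^fg$ with $g$ unitary, and put
\[
\bu=(f,\ g^*A-A_0,\ g^{-1}\Phi-\Phi_0),\qquad \Theta(\eta,\psi,\nu)=(g\eta g^{-1},\ g\psi,\ s\nu).
\]
Near $(c_0,\bx)$ in $\sC$, these are defined outside any given neighborhood of $\bx$, and there $\bu$ and $df$ vary continuously in $C^0$. When $\Phi_0=0$,
\begin{align*}
\sE(c)-s\cdot\sE(c_0)&=\Theta\big(\sD\bu+\mathcal N(\bu)\big),\\
\sD(f,a,\phi)&=(d^+_{A_0}a-2fF^+_{A_0},\ D_{A_0}\phi,\ \Delta f+d^*_{A_0}a).
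\end{align*}
Here $\mathcal N$ is a pointwise function of $\bu$ and $df$ that vanishes to second order. The operator $\sD$ is elliptic, of order two in $f$ and of order one in $(a,\phi)$. For a cutoff function $\rho$ equal to one near $\bx$, put
\[
\sE_\rho(c)=\sE(c)-s\cdot\sE(c_0)-(1-\rho)\Theta\mathcal N(\bu).
\]
This differs from $\sE$ by a tame term. It equals $\Theta\sD\bu$ where $\rho=0$.

Consider equivariant operators $\sK$ from the pairs $(\bu,\xi)$ to the sum of the target of $\sD$ and $\Upsilon$. Call $\sK$ \emph{exterior} if it has a smooth kernel that vanishes near $\bx$ in each variable.

\begin{lem}\label{lem:standard}
It suffices to prove Theorem \ref{thm:local} when $\Phi_0=0$, the geometric data do not depend on $\xi$, and the system is
\begin{equation}\label{eq:standard}
\sE_\rho(c)+\Theta\sK(\bu,\xi)=0.
\end{equation}
Here $\sK$ is exterior, $\sD+\sK$ is invertible, and $\rho$ has arbitrarily small support. The $\Upsilon$-component of $\sK$ plays the role of $\fh$.
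\end{lem}

\begin{proof}
Smooth sections supported away from $\bx$ are dense in $L^p$ and in the dual of the domain of $\sD$. So every compact equivariant operator is a norm limit of exterior operators. The same holds in families, by a partition of unity.

For any background and any exterior $\sK$, the equation
\[
\sE(c)-s\cdot\sE(c_0)+\Theta\sK(\bu,\xi)=0
\]
is a system near $(c_0,\bx)$ that is solved by $c_0$. Any path of backgrounds, and of compact perturbations of $\sD$, is therefore realized to arbitrary accuracy by the linearizations of a path of systems. Moreover, two split systems with the same geometric data and background, and with close linearizations, are joined by a straight line of split systems.

By (V2), the class $\bx^*\zeta$ thus depends only on the homotopy class of the data and of $\sL$. We may scale $\Phi_0$ to zero, and scale away the dependence of the data on $\xi$, while keeping $\sL$ fixed. We may also pass to the form \eqref{eq:standard}.

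To make $\sL$ invertible, first adjoin an unknown $\xi'$ in a bundle $\Xi'$ of weight one so that the linearization becomes surjective, with kernel $N$. Let $\zeta'$ be the class of this larger system. Imposing $\xi'=0$ recovers the original system, whose class is $\Eu(\Xi')\zeta'$ by (V2). Imposing instead an $N$-valued equation that is injective on the kernel gives a system with invertible linearization and class $\Eu(N)\zeta'$. Since $\Ind\sL=N-\Xi'$, the lemma follows.
\end{proof}

\subsection{Local structure}
Now let $\sU\to P$ be any submersion with oriented four-dimensional fibers, not necessarily compact. Suppose it carries $W$, $E_0=L_1\oplus L_2$, and sections $\bx$. Choose metrics and connections, and take $\Phi_0=0$.

A \emph{Green operator} is a smooth equivariant family of continuous operators $G$, defined on the compactly supported sections over a neighborhood of $\bx$, such that $\sD G=1$ and $G\sD=1$. These conditions are convex, and they persist when the neighborhood shrinks. A \emph{chart} for $G$ over an open subset of $P$ consists of
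\begin{itemize}
\item a family of closed manifolds containing a neighborhood $U$ of $\bx$, with extensions of the data;
\item an invertible operator $\sD+\sK$ on this family, where $\sK$ is exterior and vanishes on $U$, whose inverse restricts to $G$ on $U$.
\end{itemize}

\begin{lem}\label{lem:Green}
Green operators exist, and each has a chart near every point of $P$.
\end{lem}

\begin{proof}
Near a point of $P$, enclose $\bx$ in disjoint balls and embed these in four-spheres. For suitable $\Xi$ and $\Upsilon$, a compact equivariant perturbation of $\sD$ is invertible. As above, we can take it to be an exterior operator $\sK_0$. The inverse $G_0$ of $\sD+\sK_0$ restricts to a Green operator near $\bx$. A partition of unity on $P$ gives a global one.

Let $G$ be any Green operator and put $S=G-G_0$. Near $\bx$ we have $\sD S=0$ and $S\sD=0$, so $S$ has a smooth kernel. Choose cutoff functions $\phi_1,\phi_2$ with small supports, such that $\phi_2=1$ near $\bx$ and $\phi_1=1$ near the support of $\phi_2$. Put $G'=G_0+\phi_1S\phi_2$. Then
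\[
(\sD+\sK_0)G'=1+[\sD,\phi_1]S\phi_2,
\]
and the last term has square zero. Hence $G'$ is invertible, with inverse
\[
\sD+\sK_0+[\sD,\phi_1]S[\sD,\phi_2].
\]
This is a chart for $G$.
\end{proof}

Fix $G$ and a locally finite cover of $P$ by charts. Choose a neighborhood $V$ of $\bx$, with closure proper over $P$ and contained in the domains $U$ of these charts. Choose $\rho$ supported in $V$. Choose another cutoff function $\rho_0$, equal to one near $\bx$ and supported in the interior of $\{\rho=1\}$. Put $\bu'=(1-\rho_0)\bu$, extended by zero near $\bx$. Call a marked configuration near $(c_0,\bx)$ \emph{outgoing} if
\[
\sD\bu'=0\ \text{ outside }V,\qquad \bu'=G\sD\bu'.
\]
The \emph{local system} is the equation $\sE_\rho(c)=0$ for outgoing configurations.

In any chart, outgoing configurations correspond bijectively to pairs $(c,\xi)$ on the closed manifold that satisfy \eqref{eq:standard} outside $V$, including its $\Upsilon$-component. Indeed, the latter condition says that $(\sD+\sK)(\bu',\xi)$ is supported in $V$. This is equivalent to
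\[
(\bu',\xi)=(\sD+\sK)^{-1}\big(\sD\bu'|_V\big),
\]
which both restricts to the outgoing condition and defines the extension. Thus the local system is isomorphic to \eqref{eq:standard} in each chart. The same remains true after adding any perturbation that is supported in $V$ and depends only on the configuration near $\bar V$.

Such perturbations suffice for transversality. The equations outside $V$ are linear and surjective, and Lemma \ref{lem:perturb} applies on a domain containing $\bar V$.

The charts also give the same orientation. After the equations outside $V$ are solved, the linearization in any chart is the same Fredholm operator, from the tangent space of the outgoing configurations to $L^p(V)$. An outgoing configuration can be joined through such configurations to the background with $\ell$ small standard instantons spliced in. There the orientation is given by excision, which takes place inside $V$.

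We may therefore repeat \S\ref{subsec:virtual} with outgoing configurations. Pulling the localized class back by $\bx$, we obtain $\zeta^{\mathrm{loc}}(\bx)\in H^*(P)[m^{\pm1}]$.

\begin{prop}\label{prop:germ}
The class $\zeta^{\mathrm{loc}}(\bx)$ depends only on the germ of $(\sU,W,L_1,L_2)$ along $\bx$, and it commutes with base change. If $\bx=\bx'\sqcup\bx''$, where the two sets of sections have disjoint images, then
\[
\zeta^{\mathrm{loc}}(\bx)=\zeta^{\mathrm{loc}}(\bx')\,\zeta^{\mathrm{loc}}(\bx'').
\]
For a split system with invertible linearization, $\bx^*\zeta=\zeta^{\mathrm{loc}}(\bx)$.
\end{prop}

\begin{proof}
The choices of metric, connections, $G$, and $\rho$ can be interpolated over $P\times[0,1]$ after shrinking neighborhoods. Shrinking $V$ about the support of $\rho$ changes nothing. So (V1) and (V2) give the first assertion. For the second, take disjoint neighborhoods and a direct sum of Green operators, and use (V3). For the third, deform the system to \eqref{eq:standard} as in Lemma \ref{lem:standard}. It is then a chart over all of $P$.
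\end{proof}

\subsection{The contribution of Euclidean space}
\begin{lem}\label{lem:ADHM}
If $\sU$ is a vector bundle and all $\ell$ sections are zero, then $\zeta^{\mathrm{loc}}=\ell!\,\be^\ell\sZ_\ell(y,m+\La)$.
\end{lem}

\begin{proof}
By naturality and the splitting principle, we may take $P$ to approximate the classifying space of a torus, with $E_0$ pulled back from $P$. Compactify the fibers to round spheres, and consider the split system
\[
F_A^+=0,\qquad D_A\Phi=0,\qquad \nabla^*\nabla s=s\xi,\qquad \|s\|^2_{L^2}=\operatorname{vol}(S^4).
\]
Here $\xi\in\HH(E_0,E_0)$ is constant on each fiber. The linearization is invertible, so this system computes $\zeta^{\mathrm{loc}}$.

By Lemma \ref{lem:compact}(4), near the background the last two equations say that $s$ is a normalized element of the lowest eigenspace, which is a quaternionic line. They are regular in $(s,\xi)$. The value of $s$ at infinity determines $s$ and gives a framing. Also $D_A$ is injective, by the Weitzenb\"ock formula. Hence the solution set is an open subset $O$ of the bundle over $P$ whose fiber is the framed Uhlenbeck space $M_0(2,\ell)$.

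Perturb only the Dirac equation, to $D_A\Phi=s\psi$, where $\psi$ is supported near infinity. The new solution set is the zero set in $O$ of the projection $\mathfrak o$ of $s\psi$ to the cokernel of $D_A$. By unique continuation for that cokernel, a generic $\psi$ makes $\mathfrak o$ transverse on each level.

In the ADHM description \cite[\S\S3.3--3.4]{DK}, the cokernel is identified with the space $\CC^\ell$ on which the matrices act. The spinor corresponding to $a\in\CC^\ell$ is obtained at $x$ by applying the inverse of the ADHM Laplacian to $a$ and projecting to $E_x$. Away from the bubble points, this is continuous in the ADHM data. It vanishes when $a$ lies in a summand corresponding to bubble points. Thus $\mathfrak o$ is a continuous $U(\ell)$-equivariant map from the data lying over $O$ to $\CC^\ell$.

Let $\mathfrak M$ be the quotient by $U(\ell)$ of the data with complex moment map zero and real moment map $r\in[0,1]$. It is proper over $M_0(2,\ell)$. Its ends are $M_0(2,\ell)$ and $M(2,\ell)$, and it is a manifold with boundary away from the lower levels at $r=0$; see \cite[Chapter 3]{Na}. Extend $\mathfrak o$ continuously and equivariantly over the preimage of $O$, and make it transverse for $r>0$. Its zeros in the lower levels have codimension at least three in the resulting zero set.

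That zero set is therefore a Borel--Moore homology from the virtual class to the pushforward of $\Eu(\sV)\cap[M(2,\ell)]$. Now localize to the point $\ell\cdot0$ for the torus. The fundamental class of $\Sym^\ell\CC^2$ contributes $1/(\ell!\,\be^\ell)$, and the lemma follows.
\end{proof}

\subsection{Global structure}
\begin{proof}[Proof of Theorem \ref{thm:local}]
We must show that $\zeta^{\mathrm{loc}}$ on $\sX^\ell_P$ is the sum in \eqref{eq:local}. Tensoring by $L_1$, we may assume that $L_1$ is trivial.

The fiber power of any submersion is stratified by the partitions that record which points coincide. Along a stratum, the germ of the family is a disjoint union of vector bundles. By Proposition \ref{prop:germ} and Lemma \ref{lem:ADHM}, the class $\zeta^{\mathrm{loc}}$ restricts there to $\prod_I|I|!\,\be^{|I|}\sZ_{|I|}$, where $I$ runs over the blocks. The sum in \eqref{eq:local} has the same restriction, by the definition of the $F_k$. It remains to embed $\sX$ in a family for which restriction to the strata is injective in the degrees that concern us.

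Take $n$ large. Let $Y\subset\RR^n$ be an open set homotopy equivalent to a high finite skeleton of $B\mathrm{Spin}^c\times BU(1)$. Let $N\to Y$ be a bundle of rank $n-4$ representing the negative of the universal stable bundle. The classifying map of $(W,L_2)$ gives a fiberwise embedding $\sX\subset P\times Y$ with normal bundle $N$. So there are sections $f_b$ of $N$, depending smoothly on $b$, that vanish transversely along $X_b$.

Let $\Gamma$ be a finite-dimensional space of sections of $N$ that generates the one-jets at any $\ell$ distinct points. Put
\[
\sU=\{(b,\gamma,x): f_b+\gamma\text{ vanishes transversely at }x\}\longrightarrow P\times\Gamma .
\]
This submersion inherits a \spinc\ structure and a line bundle from $Y$. It contains $\sX$ as an open subset of its restriction to $P\times0$.

Let $\mathcal J\to Y$ be the bundle of surjections $\RR^n\to N_x$. Its fiber is $SO(n)/SO(4)$, so $\mathcal J$ approximates $B\mathrm{Spin}^c(4)\times BU(1)$. A stratum of the fiber power of $\sU$ with $k$ blocks is an affine bundle over the complement of the diagonals in $P\times\mathcal J^k$. In an arbitrarily large range of degrees, its cohomology is therefore
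\[
H^*(P)\otimes\QQ[\be,\bp,y,\La]^{\otimes k}.
\]
The Euler class of its normal bundle is $\prod_I\be_I^{|I|-1}$, which is not a zero divisor. As in \cite[\S13]{AB}, induction using the Gysin sequences shows that a class in this range vanishing on every stratum is zero. The formula thus holds for $\sU$ in degrees up to $\dim\sX_P^\ell$. By naturality it holds for $\sX$.
\end{proof}

\section{The cobordism formula}\label{sec:cobordism}
We now prove Theorem \ref{thm:cobordism}. Consider, over $B$, the PU(2)-monopole equations
\begin{equation}\label{eq:PU2}
F_A^+=\vartheta(\Phi\otimes\Phi^*)_{00},\qquad D_A\Phi=0,
\end{equation}
where $\vartheta$ is a generic automorphism of $\La^+$ close to the identity. The a priori bound on $\Phi$ in \cite[Lemma 4.4]{FL1} shows that the space $Z$ of ideal solutions is compact. Its virtual dimension is $d_\kappa+2n_a$. The equivariant class $\gamma=[z]\beta e^{\mu(\alpha)}$ has degree $d_\kappa$, so
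\begin{equation}\label{eq:zero}
\int_Z\gamma=0 .
\end{equation}

A fixed point either has $\Phi=0$, or has $E=L_1\oplus L_2$ with $\Phi\in W^+\otimes L_1$; see \cite[\S3.1]{FL2a}. These cases are disjoint, since there are no reducible anti-self-dual connections. In the second case, \eqref{eq:PU2} is a perturbed Seiberg--Witten equation for $W\otimes L_1$ \cite[\S3.3]{FL2a}. This is the perturbation that defines $M$. The surjectivity established in the proof of \cite[Proposition 2.16]{FL2a} shows that $M$ is regular for generic $\vartheta$. Thus the fixed set is the union of $\bar M^w_\kappa$ and the spaces $M\times_B\Sym^\ell_B\sX$, where on each component of $M$
\[
\ell=\kappa+\tfrac14(\La-K)^2\geq0 .
\]

\subsection{The anti-self-dual locus}
Make a small invariant perturbation near $\bar M^w_\kappa$, using Lemma \ref{lem:perturb}, so that all its levels are regular. This does not change its contribution. The restriction of $\gamma$ has top degree, so it is a combination of classes supported near points of the top level.

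Near such a point, add to the Dirac operator a finite-rank complex-linear term, defined in a Coulomb slice, that makes it surjective. The solution set becomes $\RR^{d_\kappa}\times\CC^{n_a}/{\pm1}$, where the circle acts with weight $\frac12$. The contribution to \eqref{eq:zero} is therefore
\begin{equation}\label{eq:ASD}
\tfrac12(m/2)^{-n_a}D^w_\kappa(\beta,z).
\end{equation}

\subsection{The Seiberg--Witten loci}
\begin{lem}\label{lem:mark}
Near $M\times_B\Sym^\ell_B\sX$, the equations \eqref{eq:PU2} are equivalent to a split system over $P=M$, with the same localized class up to the sign $(-1)^{c_1(L_1)^2}$. Its index is that of the normal deformation operator of \cite[\S3.4]{FL2a}.
\end{lem}

\begin{proof}
Choose a universal family of reducible solutions $(A_0,\Phi_0)$, parameterized by $\fa\in M$. Using an exponential map on $B$ and a connection on $\sX$, transport it to the nearby fibers, which are indexed by $\xi\in TB$. Since $L_1^{-1}L_2$ is not torsion, the parallel sections of $\HH(E_0,E_0)$ are the diagonal ones, and these form a copy of $\CC$. Adjoin the unknowns $\fa$, $s$, and $\xi'\in\CC$, with the equations
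\begin{equation}\label{eq:mark}
\nabla^*\nabla s=s\xi',\qquad \|s\|_{L^2}^2=\operatorname{vol}(X_b),\qquad (\Phi,s\Phi_0)_{L^2}\in\RR_{>0}.
\end{equation}
By Lemma \ref{lem:compact}(4), the lowest eigenspace is a complex line. For fixed $c$ and $\fa$, the equations \eqref{eq:mark} therefore have a unique nearby solution $(s,\xi')$, and it is regular. Varying $\fa$ changes $\nabla$ by a smooth one-form. So this solution and its derivatives in $\fa$ depend continuously on the ideal configuration.

Put $J(c,\fa)=(\xi,\operatorname{Im}s^*\nabla s,s^*\Phi-\Phi_0)\in TB\oplus L^2$. It vanishes when $c=c_0(\fa)$. Its derivative there, as $c$ moves along $M$, sends a tangent vector of $M$ to a representative of that vector in a particular gauge. This derivative is therefore injective. Let $\fh$ be the orthogonal projection of $J$ onto its image, and impose $\fh=0$.

Since $\fh(c_0(\fa),\fa)=0$ for all $\fa$, the derivative $\rd_\fa\fh$ is invertible at these points. By the inverse function theorem, $\fh=0$ determines $\fa$ uniquely, regularly, and continuously for all ideal $c$ near the fixed set. Forgetting the added unknowns thus identifies the solution sets, both before and after perturbing \eqref{eq:PU2}. By (V1) the virtual classes agree up to orientation.

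The enlarged system is split because $M$ is regular. On vectors of weight one, the linearization of \eqref{eq:mark} is the Coulomb condition, which gives the statement about the index. The sign is the one in \S\ref{subsec:virtual}.
\end{proof}

We have $c_1(L_1)=\frac12(K-\La+w)$. Put $y=\frac12\bK$ and $\lambda=m+\La-\bK$. Up to terms of order zero, the normal operator is the sum of the Dirac operator on $W\otimes L_2$ and the operator $d^*+d^+$ twisted by $L_1^{-1}L_2$. The index theorem for families, applied as in \cite[\S3.6]{FL2a}, gives
\[
\operatorname{ch}\Ind\sL=\pi_*\Big(\big(e^{m+\La-y}-2\cosh(\tfrac{\eps_1+\eps_2}2)e^\lambda\big)\hat A\Big).
\]
The logarithm of the Euler class is the sum of the logarithms of the Chern roots, and $\varphi''=\log$. Hence $1/\Eu(\Ind\sL)$ is the exponential of $\pi_*$ of the two middle terms in \eqref{eq:F}, with $m$ replaced by $m+\La$.

By Lemma \ref{lem:mu}, on the fixed locus
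\[
\mu(\alpha)=-\tfrac14\pi_*(\lambda^2\alpha)+\sum_{i=1}^\ell\alpha(x_i).
\]
Multiply the sum in \eqref{eq:local} by $\frac{q^\ell}{\ell!}\prod_ie^{\alpha(x_i)}$, integrate over the fibers, and sum over $\ell$. By the exponential formula, the result is $\exp\pi_*\sum_k(qe^\alpha)^kF_k$. Finally, $q^\kappa=q^\ell\exp\pi_*(-\frac14\lambda^2\log q)$. The total contribution of the reducibles is therefore
\[
[q^\kappa][z]\int_M(-1)^{\frac14(K-\La+w)^2}\beta\,\exp\pi_*\sF\big(\tfrac12\bK,m+\La,qe^\alpha\big).
\]
With \eqref{eq:zero} and \eqref{eq:ASD}, this proves Theorem \ref{thm:cobordism}.\qed

\section{Rationality of the free energy}\label{sec:F}
Put $\tau=\log q$. Write $\sF=\sum_d\sF_d$, where $\sF_d$ is homogeneous of degree $d$ in $(y,\eps_1,\eps_2)$, and write
\[
f=\sF|_{\eps=0}=\sum_df_d\,\frac{y^d}{d!},\qquad \sF_2=\tfrac12f_2y^2+f_\be\,\be+f_\bp\,\bp .
\]
Let $\mathsf E=m\rd_m+3\rd_\tau$. Homogeneity of \eqref{eq:F} gives
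\begin{equation}\label{eq:Euler}
\mathsf E\rd_\tau f_0=2\rd_\tau f_0,\quad \mathsf Ef_1=f_1,\quad \mathsf Ef_2=1,\quad \mathsf E\sF_d=(2-d)\sF_d\ \ (d\geq3).
\end{equation}

\subsection{The blow-up equations}
For a power series $h(C;\eps_1,\eps_2)$, define
\[
\Bl h=\frac{h(\eps_1;\eps_1,\eps_2-\eps_1)}{\eps_1(\eps_2-\eps_1)}+\frac{h(\eps_2;\eps_1-\eps_2,\eps_2)}{(\eps_1-\eps_2)\eps_2}-\frac{h(0;\eps_1,\eps_2)}{\eps_1\eps_2}.
\]
This is the equivariant integral over the blow-up of $\CC^2$, with exceptional class $C$, minus the integral over $\CC^2$. It is a power series, and $\Bl$ lowers degree by two. We have
\[
\Bl C^2=-1,\quad \Bl\be=1,\quad \Bl\bp=-3,\quad \Bl C\be=-\Bl C\bp=-\Bl C^3=\eps_1+\eps_2 .
\]
For odd $n>0$, put
\[
P_{\pm n}=\prod_{i,k\geq0,\ i+k\leq(n-3)/2}\big(y\pm(i+\tfrac12)\eps_1\pm(k+\tfrac12)\eps_2\big).
\]
This has degree $(n^2-1)/8$. We use the following theorem of Nakajima and Yoshioka.

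\begin{thm}[{\cite[\S2]{NY}, \cite[\S6]{GNY}}]\label{thm:blowup}
For $\nu\in\{0,\pm1\}$, and with $j=\nu-n$,
\[
\sum_{n\ \mathrm{odd}}(-1)^{j(j+1)/2}P_n\exp\Bl\sF\big(y+\tfrac n2C,\,m+\nu C,\,qe^{tC}\big)=\begin{cases}O(t),&\nu=0,\\ 1+O(t^3),&\nu=\pm1.\end{cases}
\]
\end{thm}

In the references, the left side appears as the partition function of the blow-up, with $e^{t\mu(C)}$ inserted, divided by that of $\CC^2$. The cases $\nu=-1$ and $\nu=0$ are $c_1=0$ and $c_1=C$. The $n$th term comes from the fixed sheaves whose two summands differ by $\sO(jC)$. The factor $P_n$ and the middle terms of \eqref{eq:F} give their normal Euler classes, and the sign comes from conjugating $H^1(\sO(-jC))$. The case $\nu=1$ follows from $\nu=-1$ by changing the signs of $\eps_1$, $\eps_2$, and $t$.

Set $\eps=0$ and $\nu=-1$, and take logarithms. The coefficients of $t$ and $t^2$ give
\begin{equation}\label{eq:contact}
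f_{m\tau}=f_{y\tau}\,\psi_x(f_{ym},Q),\qquad f_{\tau\tau}=f_{y\tau}^2\,\psi_{xx}(f_{ym},Q).
\end{equation}
Here $Q=ye^{-f_{yy}}$ and
\begin{align*}
\psi(x,Q)&=\log\sum_{n\ \mathrm{odd}}(-1)^{(n+1)/2}Q^{(n^2-1)/8}e^{nx/2}\\
&=\log(e^{-x/2}-e^{x/2})-Q(1+2\cosh x)+O(Q^2).
\end{align*}

\subsection{Terms of order at most two}
Introduce coordinates $(u,v)$, with $(u,v)=(m,1)$ at $q=0$, by
\begin{equation}\label{eq:uv}
m=\tfrac12u(3-v^2),\qquad q=\tfrac14u^3(1-v^2).
\end{equation}
Put $\omega=uv$ and $r=(1-v)/(1+v)$. Then
\begin{equation}\label{eq:deriv}
\begin{aligned}
\rd_m\log u&=\frac1{uv^2},&\rd_m\log v&=\frac{3(1-v^2)}{2uv^4},\\
\rd_\tau\log u&=-\frac{1-v^2}{2v^2},&\qquad\rd_\tau\log v&=-\frac{(1-v^2)(3-v^2)}{4v^4}.
\end{aligned}
\end{equation}
The next lemma is contained in \cite{GNY}, in other coordinates. We include a proof to fix the signs, and because we reuse one of its steps.

\begin{lem}\label{lem:second}
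We have
\begin{gather*}
\rd_\tau f_0=\tfrac14u^2(2v^2-3),\qquad \rd_\tau f_1=\omega,\qquad e^{\rd_m^2f_0}=uq^{-1/2},\qquad e^{\rd_mf_1}=r,\\
e^{f_2}=\frac{16\omega v^4}{(1-v^2)^2},\qquad e^{2f_\be}=\omega,\qquad e^{24f_\bp}=u^5v^7 .
\end{gather*}
\end{lem}

\begin{proof}
For the moment, define $u$ and $v$ by $e^{\rd_mf_1}=r$ and $\rd_\tau f_1=uv$. By \eqref{eq:F}, we have $u=m+O(q)$ and $r=(q/m^3)(1+O(q))$. At $y=0$,
\begin{gather*}
\psi_x=-\frac1{2v},\qquad \psi_{xx}=\frac{v^2-1}{4v^2},\qquad \psi_{xxx}=\frac{v^2-1}{4v^3},\\
\psi_{xQ}=\frac{4v}{1-v^2},\qquad \psi_{xxQ}=-2\,\frac{1+v^2}{1-v^2}.
\end{gather*}
So \eqref{eq:contact} gives $\rd_m\rd_\tau f_0=-u/2$ and $\rd_\tau^2f_0=-u^2(1-v^2)/4$. Differentiating the first two identities of \eqref{eq:Euler} in $\tau$ yields
\[
\rd_\tau\big(2mu+3u^2(1-v^2)\big)=2u^2(1-v^2),\qquad m\rd_\tau\log r+3\rd_\tau\omega=\omega .
\]
At order $q^k$, the first equation determines the $q^k$ coefficient of $u$, and the second then determines that of $r/q$. The functions defined by \eqref{eq:uv} satisfy both equations, by \eqref{eq:deriv}. The two definitions of $(u,v)$ therefore agree. The formula for $\rd_\tau f_0$ follows from \eqref{eq:Euler}. That for $\rd_m^2f_0$ follows by integrating $-\frac12\rd_mu$ in $\tau$.

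Now let $d\geq2$ and apply $\rd_y^{d-1}$ to \eqref{eq:contact} at $y=0$. Add $-2v$ times the first equation to $4v^2/((v^2-1)\omega)$ times the second. By the values of the derivatives of $\psi$ listed above, the result is
\begin{equation}\label{eq:recursion}
\mathsf Ef_d+\frac{16\omega v^4}{(1-v^2)^2}\,\rd_y^{d-1}Q\big|_{y=0}=\text{terms involving only }f_1,\dots,f_{d-1}.
\end{equation}
For $d=2$, the right side is $-2v\rd_m\omega+\frac{4v^2}{v^2-1}\rd_\tau\log\omega=2$. Since $\mathsf Ef_2=1$, this gives $e^{f_2}$.

The equation $\nu=-1$ of Theorem \ref{thm:blowup}, at $y=\eps=t=0$, gives
\[
f_\be-3f_\bp=\tfrac18f_2+\tfrac12\rd_m^2f_0-\psi=-\tfrac18\log u-\tfrac38\log v .
\]
Next consider the terms linear in $\eps$, at $y=t=0$. Let $\sF_3=\frac16f_3y^3+y(f_\be'\be+f_\bp'\bp)$. The equation $\nu=0$ gives
\begin{equation}\label{eq:third}
f_\be'-f_\bp'=\tfrac1{24}f_3+e^{-f_2}.
\end{equation}
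Substituting this in the equation $\nu=-1$, we find
\[
\rd_m\big(f_\be-f_\bp-\tfrac18f_2\big)=\tfrac16\rd_m^3f_0+\frac{\rd_m^2f_1}{4v}+\frac{2v\,e^{-f_2}}{1-v^2}=\frac{v^2-15}{24uv^4}.
\]
The stated values of $f_\be$ and $f_\bp$ satisfy both relations, by \eqref{eq:deriv}. They also agree with \eqref{eq:F} at $q=0$. Their differences from the true values are thus power series in $q/m^3$ with no constant term and with zero $m$-derivative, so they vanish.
\end{proof}

\subsection{Terms of higher order}\label{subsec:higher}
Put
\[
\sR^+_k=\omega^k\,\QQ\big[v^{-2},(v^2-1)^{-1}\big],\qquad \sR^-_k=v^{-1}\sR^+_k .
\]
Thus $\sR^+_0$ and $\sR^-_0$ consist of the even and the odd rational functions of $v$ whose only poles, on the whole projective line, are at $0$ and $\pm1$. By \eqref{eq:deriv},
\[
\rd_\tau\sR^\pm_k\subset\sR^\pm_k,\qquad \rd_m\sR^\pm_k\subset\sR^\mp_{k-1}.
\]

\begin{prop}\label{prop:rational}
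If $k\geq1$ or $d+i\geq3$, then the coefficients of $\rd_m^i\rd_\tau^k\sF_d$ lie in $\sR^\pm_{2-d-i}$, where the sign is $(-1)^i$.
\end{prop}

\begin{proof}
For $d\leq2$ this follows from Lemma \ref{lem:second}. Let $d\geq3$, and assume the result for smaller $d$. It suffices to show that the coefficients of $\sF_d$ lie in $\sR^+_{2-d}$.

\emph{Step 1: the coefficient of $y^d$.} At $y=0$, the derivative $\rd_x^i\rd_Q^k\psi$ lies in $\sR_0^\pm$ with sign $(-1)^i$, whenever $i\geq1$. Also $e^{\pm f_2}\in\sR^+_{\pm1}$. Hence the right side of \eqref{eq:recursion} lies in $\sR^+_{2-d}$. The part of $\rd_y^{d-1}Q$ involving $f_d$ is $-(d-1)e^{-f_2}f_d$. With \eqref{eq:Euler}, this gives $(3-2d)f_d\in\sR^+_{2-d}$.

\emph{Step 2: the other terms involving $y$.} For a polynomial $h(y,\eps)$, put $T_nh=\Bl h(y+\frac n2C,\eps)$. Expand Theorem \ref{thm:blowup} by degree in $(y,\eps)$.

For $\nu=\pm1$, let $\gamma_{n,\nu}(t)$ be the sign of the $n$th term times the exponential of the degree-zero part of its exponent. Then
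\[
\gamma_{n,-1}(0)=\gamma_{-n,1}(0)=(-1)^{(n+1)/2}e^{-(n^2-1)f_2/8}\,\frac{r^{(n+1)/2}}{1-r},
\]
and $\gamma_{1,\nu}(t)+\gamma_{-1,\nu}(t)=1+O(t^3)$. For $\nu=0$ and $t=0$, after removing a common factor, the corresponding coefficients are $\pm e^{-(n^2-1)f_2/8}$.

In degree $d-2$, the only terms involving $\sF_d$ are the multiples of $T_{\pm1}\sF_d$. By induction, all other terms have coefficients in $\sR^+\oplus\sR^-$. On them, the substitution $v\mapsto-v$ with $\omega$ fixed preserves the equation $\nu=0$ and interchanges the equations $\nu=\pm1$.

Take $t=0$. The equation $\nu=0$ shows that $(T_1-T_{-1})\sF_d$ has coefficients in $\sR^+_{2-d}$. The sum of the equations $\nu=\pm1$ shows the same for $(T_1+T_{-1})\sF_d$.

For a polynomial $h(\eps)$, put $Th=\Bl h$ and $Sh=\Bl(Ch)$. If $Sh=0$, then $h(\eps_1,\eps_2-\eps_1)=h(\eps_1-\eps_2,\eps_2)$. If also $Th=0$, then both equal $h(\eps_1,\eps_2)$, which forces $h$ to be constant. So $(S,T)$ is injective in positive degree.

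Work modulo $\sR^+_{2-d}$. Suppose that $y^jh(\eps)$ is the non-zero term of $\sF_d$ with the largest $j$. Step 1 gives $j<d$. Since $\sF$ is even in $\eps$,
\[
0=T_{\pm1}\sF_d=y^j\,Th\pm\tfrac j2y^{j-1}Sh+(\text{lower powers of }y).
\]
By injectivity, $j=0$. So only $h=\sF_d|_{y=0}$ remains, and $Th$ has coefficients in $\sR^+_{2-d}$. If $d$ is odd, then $h=0$.

\emph{Step 3: the terms not involving $y$.} Let $d$ be even, and consider degree $d-1$ at $y=0$. By Step 2, every $T_n\sF_d$ has coefficients in $\sR^+_{2-d}$. The terms not yet controlled are therefore
\[
T_{\pm1}\sF_{d+1}\big|_{y=0}\qquad\text{and}\qquad(\nu\rd_m+t\rd_\tau)Sh .
\]
The first two are negatives of each other, because $\sF_{d+1}$ is odd in $y$. The equation $\nu=0$ shows that their coefficients lie in $\sR^+_{1-d}$. The equations $\nu=\pm1$, modulo $t^2$, then show that $\rd_mSh$ has coefficients in $\sR^-_{1-d}$ and that $\rd_\tau Sh$ has coefficients in $\sR^+_{2-d}$.

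Since $m=\omega(3-v^2)/(2v)$, we have $m\sR^-_{1-d}\subset\sR^+_{2-d}$. Thus $(2-d)Sh=\mathsf ESh$ has coefficients in $\sR^+_{2-d}$. The injectivity of $(S,T)$ completes the induction.
\end{proof}

Each step of this proof is a finite linear computation. For $d\geq3$, we define
\begin{equation}\label{eq:Wd}
\sW_d=\sF_d\big|_{\omega=2,\ v=\infty,\ y=\bK/2}.
\end{equation}
At $v=\infty$, every element of $\sR^-_k$ vanishes, and $\rd_\tau$ acts on $\sR^+_k$ as multiplication by $k/4$. For $\eps=0$, a recursion of this kind at the monopole point appears in \cite{EM}.

For example, take $\omega=2$ and $v=\infty$, so that $e^{f_2}=32$. The second equation in \eqref{eq:contact}, at order $y^2$, gives $f_3=3/16$. Equation \eqref{eq:third} gives $f_\be'-f_\bp'=5/128$. The equation $\nu=-1$, at order $y$ with $\eps=t=0$, gives $f_\be'-3f_\bp'=\frac18f_3-e^{-f_2}=-1/128$. This yields the value of $\sW_3$ stated in the introduction.

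\section{Witten's formula}\label{sec:proof}
\subsection{Proof of Theorem \ref{thm:main}}
Fix $\kappa$, $\beta$, and $z$. Choose a vertical \spinc\ structure with $n_a>0$, which is possible by twisting with a power of $H$. Put
\[
\sI=\Big(\frac m2\Big)^{n_a}q^{-\kappa}\,[z]\int_M(-1)^{\frac14(K-\La+w)^2}\beta\,\exp\pi_*\sF\big(\tfrac12\bK,m+\La,qe^\alpha\big).
\]
By Theorem \ref{thm:cobordism}, $D^w_\kappa(\beta,z)$ is $-2$ times the constant term of $\sI$ in $q$.

Expand the exponent as
\[
\sum_{d,i,k}\pi_*\Big(\frac{\La^i\alpha^k}{i!\,k!}\,\rd_m^i\rd_\tau^k\sF_d\Big).
\]
The terms with $k=0$ and $d+i<2$ vanish. Those with $k=0$ and $d+i=2$ add up to
\[
\tfrac18K^2f_2+\tfrac12(K\cdot\La)\rd_mf_1+\tfrac12\La^2\rd_m^2f_0+\chi f_\be+3\sigma f_\bp .
\]
Put $n_s=\frac18(K^2-\sigma)$ and $\ell_\pm=\kappa+\frac14(\La\pm K)^2$. By Lemma \ref{lem:second}, the exponential of this sum, multiplied by $(m/2)^{n_a}q^{-\kappa}$, is
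\begin{equation}\label{eq:Pi}
\Pi=\omega^{\,n_s+\frac12(\chi+\sigma)-4\kappa}\,(2v)^{4n_s+4\kappa+\sigma}\,\frac{(3-v^2)^{n_a}}{(1-v)^{\ell_-}(1+v)^{\ell_+}} .
\end{equation}
All the exponents are integers. Proposition \ref{prop:rational} applies to every remaining term, and only finitely many of them contribute.

A term with coefficient in $\sR^\pm_a$ has cohomological degree $-2a$ plus the degree of its factors $\alpha_i$. The component of $M$ has dimension $2n_s-\frac12(\chi+\sigma)+\dim B$, and $\deg\beta+\deg z=d_\kappa$. It follows that the total power of $\omega$ in $\sI$ is zero. So $\sI$ is a rational function of $v$ alone, and we may compute it with $\omega=2$.

We claim that $\sI$ is even. Replace $(v,\omega,\bK)$ by $(-v,-\omega,-\bK)$. By Proposition \ref{prop:rational}, the remaining terms in the exponent are unchanged. The factor $\Pi$ is multiplied by $(-1)^{n_s+(\chi+\sigma)/2+\sigma}$, and the sign in $\sI$ is multiplied by $(-1)^\sigma$. On the other hand, complex conjugation identifies $M$ with the moduli space for another perturbation. It sends $\bK$ to $-\bK$ and changes the orientation by $(-1)^{n_s+(\chi+\sigma)/2}$. Since $b^+>\dim B+1$, the integral does not depend on the perturbation \cite{LL}. The signs cancel, which proves the claim.

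With $m$ fixed, \eqref{eq:uv} gives
\[
d\log q=\frac{-4v^3\,dv}{(1-v^2)(3-v^2)} .
\]
The form $\sI\,d\log q$ is regular at $v^2=3$, because $n_a>0$. Its residues at $v=\pm1$ are equal, and each is the constant term of $\sI$ in $q$. The function $\Pi$ has degree zero in $v$, so $\sI$ is finite at infinity. The residue theorem now gives
\begin{equation}\label{eq:residue}
D^w_\kappa(\beta,z)=4\,\sI(\infty)+\Res_{v=0}\,\sI\,d\log q .
\end{equation}

We evaluate the first term. At $\omega=2$ and $v=\infty$,
\[
\Pi=(-1)^{n_a+\ell_-}\,2^{\frac18(5K^2+4\chi+7\sigma)},\qquad n_a+\ell_-\equiv\tfrac12(\La^2-K\cdot\La)\pmod2 .
\]
Write $K=K_0+2a$, where $K_0=\La-w$ is characteristic. The total sign has exponent
\[
a^2+\tfrac12(K_0+w)\cdot(w-2a)\equiv\tfrac12(w^2+w\cdot K)\pmod 2 .
\]
In the exponential, the terms with odd $i$ vanish at $v=\infty$. So do those with even $i>0$, because each is the $m$-derivative of an element of $\sR^-$ and so is $O(v^{-2})$, with one exception to check: $\rd_m^2f_1=-3/(\omega v^2)$, which also vanishes. For $i=0$, we have at this point
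\[
\rd_\tau f_0=2,\qquad y\,\rd_\tau f_1=\bK,\qquad \rd_\tau\sF_2=\tfrac1{32}(\bK^2+4\be+\bp),
\]
and $\rd_\tau$ acts on $\sR^+_{2-d}$ as $(2-d)/4$. Summing over $k$ and using \eqref{eq:Wd}, we obtain $\pi_*\sW(\alpha)$. Thus $4\sI(\infty)$ is the right side of \eqref{eq:main}. In particular, it does not depend on $\La$.

It remains to show that the last term of \eqref{eq:residue} vanishes. Twist $W$ so that $\La$ becomes $\La+4jH$, for a large integer $j$. This does not change the sign in $\sI$, or the integral over $M$ of any given class. The order of the pole at $v=0$ is bounded independently of $j$. By \eqref{eq:Pi}, each Laurent coefficient of $3^{-n_a}\sI$ at $v=0$ is a polynomial in $j$.

The residue is therefore $3^{n_a(j)}p(j)$ for a polynomial $p$, and $n_a(j)$ grows quadratically because $H^2>0$. But \eqref{eq:residue} shows that the residue is independent of $j$. Hence $p=0$, and the theorem follows.\qed

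\subsection{Families with finite monodromy}
\begin{proof}[Proof of Corollary \ref{cor:finite}]
After passing to a finite cover, the monodromy fixes every line bundle and every \spinc\ structure on $X$. Since $b_1=0$, the automorphism group of either is homotopy equivalent to $S^1$. The only obstruction to extending it over $\sX$ therefore lies in $H^3(B;\ZZ)$. Rationally, this obstruction is a multiple of the differential $d_3$ of its Chern class in the Serre spectral sequence.

Take an orthogonal basis $a_i$ of $H^2(X;\QQ)$; it has at least two elements. For $i\neq k$ we have $d_3(a_i)a_k+d_3(a_k)a_i=0$, so $d_3=0$. The obstructions are thus Bocksteins of classes in $H^2(B;\ZZ/n)$, and finitely many of them suffice. The homotopy fiber of these classes has the rational homology of $B$. By Thom's theorem, a multiple of $[B]$ is represented there by a closed oriented manifold $B'$.
\end{proof}

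\subsection{The case of a single manifold}\label{subsec:point}
Let $B$ be a point and $b^+>1$. The family is then polarized. The usual invariants for arbitrary $w$ are defined on the blow-up, with the exceptional class added to $w$, and this class is admissible.

If $X$ has Seiberg--Witten simple type, only the components with $K^2=2\chi+3\sigma$ contribute. The power of two in \eqref{eq:main} is then $2^{2-c(X)}$. For $\alpha$ dual to $h+\theta x$, where $x$ is the point class,
\[
\pi_*\sW(\alpha)=\tfrac12Q_X(h,h)+\langle K,h\rangle+2\theta .
\]
Thus $X$ has simple type in the sense of \cite{KM}, and \eqref{eq:Witten} holds in all degrees. Both sides of \eqref{eq:Witten} change by the same factor under the blow-up, so it holds for every $w$.

Finally, we recover the vanishing assertion of \cite[Theorem 1.1]{FL2a}. There $\La$ is orthogonal to the basic classes and $\La^2=2-(\chi+\sigma)$. Write $c=c(X)$. For invariants of degree $2\delta$, every basic class has level $\frac14(\delta+2-c)$, and $n_a=\frac14(c+2-\delta)$.

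By Theorem \ref{thm:cobordism}, the invariants vanish for $\delta<c-2$. By \eqref{eq:Witten} and parity, the Seiberg--Witten series therefore vanishes modulo $h^{c-4}$. For $\delta=c-2$ the level is zero, and Theorem \ref{thm:cobordism} gives
\[
D^w_X(xh^{c-4})=\pm2^{2-c}\sum_{\mathfrak s}(-1)^{\frac12(w^2+w\cdot c_1(\mathfrak s))}SW_X(\mathfrak s)\langle c_1(\mathfrak s),h\rangle^{c-4}.
\]
Equation \eqref{eq:Witten} gives the same expression with $2^{3-c}$ in place of $\pm2^{2-c}$. So this sum is zero, and by parity both series vanish modulo $h^{c-2}$.

\end{document}
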